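\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Large solutions of the defocusing fNLS equation]{Modified scattering for large solutions to the defocusing cubic fractional Schr\"odinger equation}
\author{Claude}
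\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing cubic Schr\"odinger equation on the line with dispersion $|D|^{\alpha+1}$. For every $\alpha>(\sqrt3-1)/2$ and for data of arbitrary size in the weighted energy space, we prove sharp decay in $L^4$ and modified scattering with a logarithmic phase correction. The convergence has a polynomial rate whose exponent does not depend on the data. The range includes the capillary dispersion $|D|^{3/2}$ and the biharmonic equation. The proof relies on the conservation of mass, momentum and energy, and needs neither integrability nor Galilean invariance.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the defocusing cubic fractional nonlinear Schr\"odinger (fNLS) equation
\begin{equation}\label{eq}
\ii\partial_tu-|D|^{\alpha+1}u-|u|^2u=0,\qquad u(0)=u_0,
\end{equation}
where $u:\R_t\times\R_x\to\mathbb C$, $D=-\ii\partial_x$ and $\alpha>0$. Our aim is to describe its solutions for large times, with no restriction on their size.

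Equation \eqref{eq} is one of the wave turbulence models of \cite{MMT}. The value $\alpha=1/2$ gives the dispersion relation of capillary waves in deep water, $\alpha=1$ the integrable cubic NLS equation, and $\alpha=3$ the biharmonic equation. We write
\[
\sigma=\alpha+1,\quad \sigma'=\frac{\sigma}{\sigma-1},\quad a(\xi)=|\xi|^\sigma,\quad \eta=(a')^{-1},\quad a^*(y)=(\sigma-1)|y/\sigma|^{\sigma'} .
\]
Thus $\eta(y)$ is the frequency with group velocity $y$, and $a^*$ is the Legendre transform of $a$. The flow conserves the mass $\|u\|_{L^2}^2$ and the energy
\[
E(u)=\int_\R\Big(\big||D|^{\sigma/2}u\big|^2+\frac12|u|^4\Big)dx .
\]
Since $H^{\sigma/2}$ is an algebra, \eqref{eq} is globally well-posed in that space. The cubic nonlinearity is of long range, so one expects scattering only after a logarithmic phase correction. The following is known in this direction.

\begin{itemize}
\item Small localized data. Modified scattering for $\alpha=1$ goes back to Ozawa \cite{Oz} and Hayashi and Naumkin \cite{HN}; see also \cite{IT0}. It was obtained for $\alpha=-1/2$ by Ionescu and Pusateri \cite{IP}, for further values in \cite{HN2}, and for all $-1<\alpha<1$, $\alpha\ne0$, by Saut and Wang \cite{SW}.

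\item Small data without localization. Ifrim and Tataru proved global $L^6$ and bilinear bounds for large classes of defocusing cubic flows \cite{IT1,IT4}; see also \cite{IMT}.

\item Large data, $\alpha=1$. Deift and Zhou obtained the asymptotics by inverse scattering \cite{DZ1}, and treated small perturbations of the equation \cite{DZ2}. Without integrability, there are results for highly oscillating data \cite{CN}, results under an $L^\infty$ control of the solution \cite{GO}, and constructions of modified wave operators for large final states \cite{KM,ShW}.

\item Large data, fractional dispersion. Scattering is known for some defocusing equations with higher, short range powers, see for instance \cite{CLS}. We know of no description of the large solutions of \eqref{eq} for any $\alpha\neq1$.
\end{itemize}

Saut and Wang \cite{SW} observe that small data methods do not see the sign of the nonlinearity. They expect all solutions of the defocusing equation to disperse in the energy subcritical range, and they single this out as a delicate question. We answer it for
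\begin{equation}\label{range}
\alpha>\alpha_0:=\frac{\sqrt3-1}{2}=0.366\ldots,\qquad\text{that is,}\qquad \sigma'<2\sigma+1,
\end{equation}
and for data in the weighted energy space
\[
\Sigma=\{u\in H^{\sigma/2}(\R):\ \jb{x}^{\sigma'/2}u\in L^2(\R)\}.
\]
Throughout the paper, $C_0$ denotes constants which depend only on $\alpha$ and on an upper bound for $\|u_0\|_\Sigma$.

The first result concerns the decay of the solution and the limit of its density.

\begin{theorem}\label{th1}
Let $\alpha>\alpha_0$. There is $\kappa=\kappa(\alpha)>0$ with the following property. For every $u_0\in\Sigma$ the solution of \eqref{eq} belongs to $C(\R;\Sigma)$ and satisfies
\begin{equation}\label{decay}
\|u(t)\|_{L^q}\le C_0\,t^{-(\frac12-\frac1q)},\qquad 2\le q\le4,\quad t\ge1 .
\end{equation}
Moreover the density $\rho(t,y)=t|u(t,ty)|^2$ has a limit $\rho_\infty\in L^1\cap L^2$, and
\begin{equation}\label{rholim}
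\|\rho(t)-\rho_\infty\|_{L^2}\le C_0\,t^{-\kappa},\qquad t\ge1 .
\end{equation}
\end{theorem}

The second result is modified scattering for the same data.

\begin{theorem}\label{th2}
Let $\alpha>\alpha_0$. There is $\kappa=\kappa(\alpha)>0$ with the following property. Let $u_0\in\Sigma$, and let $f(t)=e^{\ii t|D|^{\alpha+1}}u(t)$ be the profile of the solution. Then there is $w_\infty\in L^2$, with $\|w_\infty\|_{L^2}=\|u_0\|_{L^2}$, such that for $t\ge1$
\begin{equation}\label{scat}
\Big\|\exp\Big(\frac{\ii|\xi|^{1-\alpha}}{\alpha(\alpha+1)}|w_\infty(\xi)|^2\log t\Big)\widehat f(t,\xi)-w_\infty(\xi)\Big\|_{L^2_\xi}\le C_0\,t^{-\kappa}.
\end{equation}
The function $W=e^{-\ii\pi/4}a''(\eta)^{-1/2}w_\infty(\eta)$ satisfies $|W|^2=\rho_\infty$, and
\begin{equation}\label{phys}
u(t,x)=t^{-1/2}\exp\Big(\ii ta^*\big(\tfrac xt\big)-\ii\big|W\big(\tfrac xt\big)\big|^2\log t\Big)\Big(W\big(\tfrac xt\big)+r\big(t,\tfrac xt\big)\Big),
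\end{equation}
where $\|r(t)\|_{L^2}\le C_0t^{-\kappa}$ and $\|r(t)\|_{L^4}\to0$ as $t\to\infty$.
\end{theorem}

In the small data theory one shows that the weighted norm of $f$ grows at most like $t^{C\varepsilon^2}$, where $\varepsilon$ is the size of the data. This is useless when $\varepsilon$ is large. Our proof does not estimate the linearized equation at all. It has three ingredients.

The first is a monotonicity formula, which for $\alpha=1$ is the pseudo-conformal law of Ginibre and Velo \cite{GV}. For $\alpha\ne1$ there is no pseudo-conformal symmetry, and the sign comes from the convexity of $a$ instead. The formula gives \eqref{decay}. It also shows that $\cD(T)=\int_T^\infty K\,dt/t$ is finite, where $K/t$ is the kinetic energy relative to the frequency $\eta(x/t)$. This is not yet enough to control the phase, for which we need a rate.

The second ingredient is an equipartition inequality. On average over $t\sim T$, the density $\rho$ is within $O(K^{1/2})$, in $L^2$, of a time independent function $b$ which varies slowly on the distance travelled by sound. The constant must not depend on the solution, although $\rho$ is not known to be bounded. We therefore work on intervals whose length is adapted to the local density. On each of them we test the momentum equation against a truncated primitive of the density. Testing against the primitive itself is the idea behind the interaction Morawetz inequality \cite{CKSTT,PV,IT1} and the pressure estimate for compressible fluids \cite{Li}. Our truncation is the slope-constrained projection, which Yang, and Liu and Yang, used as a virial multiplier in the blow-up problem for the focusing NLS equation; see \cite{LY}.

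The third ingredient is an estimate of the energy relative to $b$, in the spirit of \cite{Da}. Up to a contribution from the zero velocity, where $a''$ is singular or vanishes, it gives $\cD(MT)\le C(\cD(T)-\cD(MT))$ with universal $C$ and $M$. Widman's hole-filling argument \cite{Wi} then produces a polynomial rate.

Some comments on the scope of the theorems are in order.

\begin{remark}
By \eqref{phys}, the rate \eqref{decay} is optimal for every nonzero solution. For $\alpha>2$ it is faster than the linear rate. Indeed, if $u_0$ is a Schwartz function with $\widehat{u_0}(0)\neq0$, scaling shows that the $L^4$ norm of the free solution is at least $ct^{-3/(4\sigma)}$ for large $t$. The same results hold as $t\to-\infty$, by time reversal.
\end{remark}

\begin{remark}
Condition \eqref{range} holds exactly when the linear flow preserves $\Sigma$. We do not treat the range $0<\alpha\le\alpha_0$, nor the modified fractional KdV equation of \cite{SW}. Also, our convergence is in $L^2$ and $L^4$. We do not prove the bound $\|u(t)\|_{L^\infty}\lesssim t^{-1/2}$, which \cite{SW} obtains for small data.
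\end{remark}

\noindent{\bf Notation and conventions.}
We assume \eqref{range} from now on; in particular $\sigma>4/3$ and $\sigma'<4$. The norm and the inner product of $L^2$ are $\|\cdot\|$ and $(\cdot,\cdot)$, the Fourier transform is unitary, and $B(y,r)=[y-r,y+r]$. The constants $C$, and those implied by $\lesssim$ and $\sim$, \emph{do not depend on the solution}. We write $T_0$ for a large time with the same dependence as $C_0$, and
\[
\Av_Tg=\frac3T\int_{4T/3}^{5T/3}g(t)\,dt .
\]
We fix an even $\chi_0\in C_c^\infty(\R)$ which equals $1$ on $[-4,4]$.

Set $\Lambda=\jb x^{\sigma'}+\jb\xi^\sigma$ and $\hbar=\jb x^{-1}\jb\xi^{-1}$. If $\mathsf w$ is a product of powers of $\Lambda$, $\jb x$ and $\jb\xi$, then $\bS(\mathsf w)$ is the class of symbols with $|\partial_x^j\partial_\xi^kc|\le C_{jk}\mathsf w\jb x^{-j}\jb\xi^{-k}$, and $c^w$ is the Weyl quantization. We use the following facts \cite[Sections 18.5 and 18.6]{Ho}. The operator $c^w$ is bounded on $L^2$ if $c\in\bS(1)$, and compact if $c\in\bS(\hbar)$. If $c_i\in\bS(\mathsf w_i)$, the operators
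\[
c_1(x,D)-c_1^w,\qquad c_1^wc_2^w-\big(c_1c_2+\tfrac1{2\ii}\{c_1,c_2\}\big)^w,\qquad \ii[c_1^w,c_2^w]-\{c_1,c_2\}^w
\]
have symbols in $\bS(\mathsf w_1\hbar)$, $\bS(\mathsf w_1\mathsf w_2\hbar^2)$ and $\bS(\mathsf w_1\mathsf w_2\hbar^3)$ respectively. Here $\{c_1,c_2\}=\partial_\xi c_1\partial_xc_2-\partial_xc_1\partial_\xi c_2$. Symbols in $\bS(\Lambda)$ define bounded forms on $\Sigma$. By Young's inequality, $\jb x\jb\xi+\jb x^{\sigma'-1}\jb\xi^{\sigma-1}\lesssim\Lambda$. We put $\mathcal A=(x\xi)^w$.

Theorem \ref{th1} is proved in Section \ref{s2}, which contains the main argument. Theorem \ref{th2} is deduced in Section \ref{s3}. Two technical lemmas are proved in the Appendix.

\section{Proof of Theorem \ref{th1}}\label{s2}

\subsection{Decay estimates}

Fix a smooth even function $\tilde a$ with $\tilde a''>0$ and $\tilde a=a$ for $|\xi|\ge1$, and let $a_0=a-\tilde a$. Let $\Phi$ be the Legendre transform of $\tilde a$, and let $\tilde\eta=\Phi'=(\tilde a')^{-1}$. These two functions agree with $a^*$ and $\eta$ for $|x|\ge\sigma$. Define
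\begin{gather*}
\Gamma=\{\xi=\tilde\eta(x)\},\qquad \zeta(\xi)=\xi\jb\xi^{\sigma/2-1},\qquad l=\zeta(\xi)-\zeta(\tilde\eta(x))\in\bS(\Lambda^{1/2}),\\
\cL=l^w,\qquad \cR(v)=\|\jb x^{-\sigma'/2}v\|^2,\qquad \cK(v)=\|\cL v\|^2+\cR(v).
\end{gather*}
We say that an operator $B$ is of \emph{lower order} if, for every $\varepsilon>0$,
\[
|(Bv,v)|\le\varepsilon\cK(v)+C_\varepsilon\cR(v),\qquad v\in\Sigma .
\]
The next lemma is proved in the Appendix.

\begin{lemma}\label{calc}
\emph{(i)} If $c\in\bS(\mathsf w)$ vanishes on $\Gamma$, then $c/l\in\bS(\mathsf w\Lambda^{-1/2})$.

\emph{(ii)} If $c\in\bS(\Lambda^{1/2})$ vanishes on $\Gamma$, or if $c\in\bS(\Lambda^{1/2}\hbar)$, then $\|c^wv\|^2\lesssim\cK(v)$. If $c\in\bS(\Lambda\hbar^2)$, then $|(c^wv,v)|\lesssim\cK(v)$. These bounds are uniform on bounded sets of symbols.

\emph{(iii)} The operator $a_0(D)$ is bounded on $\Sigma$, and $\|\jb x^{\sigma'/2}a_0(D)v\|^2\lesssim\cK(v)$.

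\emph{(iv)} The following are of lower order: $c^w$ for $c\in\bS(\Lambda\hbar^2)$; $\cL c^w\cL$ for $c\in\bS(\hbar)$; bounded functions of $x$ with compact support; bounded functions of $D$ supported in $[-1,1]$; and $[a_0(D),\Phi]$.
\end{lemma}

We use the self-similar unknown $v(t,x)=t^{1/(2\sigma)}u(t,t^{1/\sigma}x)$, which solves
\begin{equation}\label{veq}
\ii t\partial_tv=\big(a(D)-\sigma^{-1}\mathcal A\big)v+t^{1/\sigma'}|v|^2v .
\end{equation}
Under the substitution $x=t^{1/\sigma'}y$ we have $|v|^2dx=\rho\,dy$ and $t^{1/\sigma'}|v|^4dx=\rho^2dy$. Let
\[
K(t)=\cK(v(t)),\qquad B_0=a(D)-\mathcal A+\Phi,\qquad H(t)=(B_0v,v)+\tfrac12\|\rho(t)\|^2 .
\]

\begin{proposition}\label{mono}
If $u_0\in\Sigma$, then $u\in C(\R;\Sigma)$, and for $t\ge1$
\begin{gather}
C^{-1}K-C_0t^{-1/8}\le(B_0v,v)\le CK,\qquad tH'\le-C^{-1}K+C_0t^{-1/8},\label{H}\\
K(t)+\|\rho(t)\|^2+\int|y|^{\sigma'}\rho(t)\,dy+\int_1^\infty K(s)\frac{ds}s\le C_0.\label{apriori}
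\end{gather}
\end{proposition}

\begin{proof}
The symbol of $[\tilde a(D),\Phi]$ is in $\bS(\Lambda)$, so $e^{-\ii t\tilde a(D)}$ is a strongly continuous group on $\Sigma$. The map $u\mapsto a_0(D)u+|u|^2u$ is locally Lipschitz on $\Sigma$, and its value has norm $\lesssim(1+\|u\|_{L^\infty}^2)\|u\|_\Sigma$. The conservation laws bound $\|u\|_{L^\infty}$. Hence $u\in C(\R;\Sigma)$ and $\|u(1)\|_\Sigma\le C_0$. The identities below involve only forms which are continuous on $\Sigma$, and they are justified by density in the Duhamel formula for this group.

We have $H=tE(u)-(\mathcal Au,u)+(\Phi v,v)$, and the virial identity reads
\[
\frac d{dt}(\mathcal Au,u)=\sigma(a(D)u,u)+\frac12\|u\|_{L^4}^4 .
\]
The quartic terms cancel in $H'$. Using \eqref{veq} for $(\Phi v,v)$, we get
\[
tH'=-(B_1v,v),\qquad B_1=(\sigma-1)a(D)-\ii[a(D),\Phi]+\sigma^{-1}x\Phi' .
\]
Note that $\xi\tilde a'-\tilde a=(\sigma-1)a$ for $|\xi|\ge1$, and $\tilde a(\tilde\eta)=\sigma^{-1}x\Phi'$ for $|x|\ge\sigma$. By Lemma \ref{calc}(iv), the operators $B_i-\beta_i^w$ are therefore of lower order, where
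\[
\beta_0=\tilde a(\xi)-\tilde a(\tilde\eta)-\tilde a'(\tilde\eta)(\xi-\tilde\eta),\qquad
\beta_1=\tilde a(\tilde\eta)-\tilde a(\xi)-\tilde a'(\xi)(\tilde\eta-\xi).
\]
Since $\tilde a''\sim\jb\xi^{\sigma-2}$ and $\sigma>1$, we have
\[
\beta_0\sim\beta_1\sim(\xi-\tilde\eta)^2(\jb\xi+\jb{\tilde\eta})^{\sigma-2}\sim l^2 .
\]
Two applications of Lemma \ref{calc}(i) give $\beta_i=q_il^2$, with $q_i\in\bS(1)$ and $q_i\ge2c>0$. The first order terms cancel in the symbol of $\cL q_i^w\cL$, so this symbol differs from $\beta_i$ by an element of $\bS(\Lambda\hbar^2)$. Also $q_i^w=c+(((q_i-c)^{1/2})^w)^2$ up to an operator with symbol in $\bS(\hbar)$. It follows that
\[
C^{-1}\cK(v)-C\cR(v)\le(B_iv,v)\le C\cK(v),\qquad i=0,1 .
\]
Finally,
\[
\cR(v)=\int\jb{t^{1/\sigma'}y}^{-\sigma'}\rho\,dy\lesssim t^{-1/(2\sigma')}\|\rho\|\le t^{-1/8}\|\rho\| .
\]
Thus $H+C\gtrsim1+K+\|\rho\|^2$ and $tH'\le-C^{-1}K+Ct^{-1/8}(H+C)$. Gronwall's inequality gives \eqref{H} and all of \eqref{apriori} except the moment bound. That bound follows from
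\[
t\int|y|^{\sigma'}\rho\,dy\lesssim\|\cL v\|^2+\|v\|_{H^{\sigma/2}}^2\le C_0t. \qedhere
\]
\end{proof}

Since $\|\rho\|^2=t\|u\|_{L^4}^4$, this proves \eqref{decay}.

\subsection{The main estimates}

The rest of Theorem \ref{th1} is contained in the following statement.

\begin{proposition}\label{rate}
There are $\gamma=\gamma(\sigma)\in(0,1)$ and $\rho_\infty\in L^1\cap L^2$ such that
\begin{equation}\label{Krate}
K(t)+\|\rho(t)-\rho_\infty\|^2\le C_0t^{-\gamma},\qquad t\ge1 .
\end{equation}
\end{proposition}

\subsubsection{Reduction of \eqref{Krate}}

Let $d=2\sigma'+1$ and $\cD(T)=\int_T^\infty K\,dt/t$. We reduce \eqref{Krate} to the next proposition.

\begin{proposition}\label{comp}
There are $\varepsilon_1>0$ and $M_1\ge2$, depending only on $\sigma$, with the following property. Assume that $T\ge T_0$, that $T^2y_1^d\ge T^{-1/100}$, and that
\begin{equation}\label{hyp}
\int_{|y|<R}\rho(t)^2dy\le\varepsilon_1T^2R^d\qquad\text{for all }R\ge y_1,\ t\in[T,2T].
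\end{equation}
Then there is $b\in L^2$, with $0\le b\lesssim T|y|^{\sigma'}$, such that
\begin{multline}\label{compest}
\cD(2T)+\sup_{t\ge2T}\big(K(t)+\|\rho(t)-b\|^2\big)\\
\lesssim\int_T^{M_1T}K\frac{dt}t+\Av_T\int_{|y|<y_1}\rho^2dy+C_0T^{-1/10}.
\end{multline}
\end{proposition}

The second term on the right is controlled by a Morawetz estimate. It says that the averaged pressure cannot concentrate at the origin unless $K$ is large.

\begin{lemma}\label{origin}
Let $T\ge1$, $Ty_0^{\sigma'}\ge1$ and $0<\theta\le1/10$. Assume that $\int_{|y|<y_0}\rho^2dy\le Z$ on $[T,2T]$, and let $\Delta=\int_T^{2T}K\,dt/t$. Then
\[
\Av_T\int_{|y|<\theta y_0}\rho^2dy\le C\theta Z+C_\theta\Big(\Delta+\Delta^{1/2}\big(T^2y_0^dZ\big)^{1/4}\Big).
\]
\end{lemma}

\begin{proof}
Let $Y=T^{1/\sigma'}y_0$. Suppose that $c\in\bS(\Lambda)$ vanishes on $\Gamma$ and is supported in $|x|\le Y$. By Lemma \ref{calc}(i) we can write $c=ql^2+g(x)l$, where $q\in\bS(1)$ and $g\in\bS(\jb x^{\sigma'/2})$ is the restriction of $c/l$ to $\Gamma$. Then $c^w-\cL q^w\cL-\frac12(g\cL+\cL g)$ has its symbol in $\bS(\Lambda\hbar^2)$. So for $t\in[T,2T]$
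\begin{equation}\label{cw}
|(c^wv,v)|\lesssim K+K^{1/2}\Big(Y^{\sigma'}\int_{|y|<y_0}\rho\,dy\Big)^{1/2}\lesssim K+K^{1/2}\big(T^2y_0^dZ\big)^{1/4}.
\end{equation}

Choose $\psi_0\in C_c^\infty(-1,1)$ with $\psi_0'=1$ on $[-2\theta,2\theta]$ and $\psi_0'\ge-C\theta$ everywhere. Put $\psi(x)=Y\psi_0(x/Y)$ and $c=\psi(x)(\xi-\tilde\eta(x))$. The seminorms of $\psi$ in $\bS(\jb x)$ are bounded in terms of $\theta$. By \eqref{veq},
\[
t\frac d{dt}(c^wv,v)=\frac12\int\psi'(t^{1/\sigma'}y)\rho^2dy+\big(\ii[a(D)-\sigma^{-1}\mathcal A,c^w]v,v\big).
\]
The bracket $\{\tilde a-x\xi/\sigma,c\}$ belongs to $\bS(\Lambda)$. Its restriction to $\Gamma$ is $\psi\,(\tilde\eta/\sigma-x\tilde\eta'/\sigma')$, which vanishes for $|x|\ge\sigma$. The remainder in the commutator with $\tilde a(D)$ has its symbol in $\bS(\Lambda\hbar^2)$. Moreover, by Lemma \ref{calc}(ii) and (iii),
\[
|([a_0(D),c^w]v,v)|\le2\|\jb x^{\sigma'/2}a_0(D)v\|\,\|\jb x^{-\sigma'/2}\chi_0(D)c^wv\|\le C_\theta K .
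\]
Hence the commutator term, like $(c^wv,v)$, is bounded by $C_\theta$ times the right side of \eqref{cw}. Multiply the identity by a nonnegative smooth function of $t/T$, supported in $(1,2)$ and equal to $1$ on $[4/3,5/3]$. Integrating with respect to $dt/t$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rate}, assuming Proposition \ref{comp}]
Define
\[
\cZ(T)=\sup_{t\ge T}\ \sup_{R>0}\Big(\int_{|y|<R}\rho(t)^2dy-T^2R^d\Big)\in[0,C_0].
\]
Let $T\ge T_0$, and let $M\ge M_1$ be a large constant depending only on $\sigma$. Set
\[
Z=\cZ(T)+T^{-1/100},\qquad T^2y_0^d=Z,\qquad y_1=M^{-1/d}y_0 .
\]
Since $\sigma'/d<4/9$, we have $Ty_0^{\sigma'}\ge1$. For $t\ge T$ and $R\ge y_1$,
\[
\int_{|y|<y_0}\rho^2dy\le2Z,\qquad \int_{|y|<R}\rho^2dy\le Z+T^2R^d\le\frac2M(MT)^2R^d .
\]
So Proposition \ref{comp} and Lemma \ref{origin} apply at time $MT$. Let $\cX$ be the left side of \eqref{compest} at that time, and let $\Delta=\cD(T)-\cD(M^2T)$. For $M$ large we obtain
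\begin{equation}\label{X}
\begin{split}
\cX&\le CM^{-1/d}Z+C_M(\Delta+\Delta^{1/2}Z^{1/2})+C_0T^{-1/10}\\
&\le\tfrac1{12}\cZ(T)+C\Delta+C_0T^{-1/100}.
\end{split}
\end{equation}
For $t\ge M^2T$ and all $R>0$ we have $\int_{|y|<R}\rho^2dy\le2\cX+C(MT)^2R^d$. Hence $\cZ(M^2T)\le2\cX$ if $M$ is large. Also $\cD(M^2T)\le\cX$. So there is $C_1=C_1(\sigma)$ such that
\[
(C_1+1)\cD(M^2T)+\cZ(M^2T)\le C_1\cD(T)+\tfrac14\cZ(T)+C_0T^{-1/100}.
\]
By iteration, $\cD(T)+\cZ(T)\le C_0T^{-\gamma}$ for some $\gamma=\gamma(\sigma)\in(0,1/100)$. Now \eqref{X} gives $K(t)+\|\rho(t)-\rho(t')\|^2\le C_0T^{-\gamma}$ for $t,t'\ge M^2T$. Together with \eqref{apriori}, this proves \eqref{Krate}.
\end{proof}

\subsubsection{Local conservation laws}

Let $\Omega_j=a'([2^{-j},2^j])$. For $N\in\pm2^{\mathbb Z}$, the function
\[
u_N(t,x)=|N|^{-\sigma/2}u(|N|^{-\sigma}t,x/N)
\]
solves \eqref{eq}. This rescaling sends the time $t$ to $t_N=|N|^\sigma t$. It sends the \emph{sector} $\Omega_j^N=\{y:2^{-j}\le\eta(y)/N\le2^j\}$ to $\Omega_j$. It preserves the values of $\rho$, and the original measure $dy$ is $|N|^{\sigma-1}$ times the new one.

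We call $(t,N)$ \emph{admissible} if $t\ge T_0$ and $t_N\ge t^{1/10}$. In that case $\|u_N\|_{H^{\sigma/2}}\le C_0t_N^C$. A quantity is \emph{negligible} if it is bounded by $C_jC_0t_N^{-j}$ for every $j$. When we work in one sector, we drop the index $N$ from $u$, $\rho$, $t$ and $T$, and we write $y=x/t$ and $\eta=\eta(y)$.

Fix an even Schwartz function $\varphi\ge0$, with $\int\varphi=1$ and $\varphi(0)>0$, such that the symbol $\vartheta$ of the convolution with $\varphi$ is supported in $[-2^{-20},2^{-20}]$. To a symbol $\tau(\eta,\xi,\xi')$ we associate the density
\[
\tau[f,g](x)=\frac1{2\pi}\iint e^{\ii x(\xi-\xi')}\vartheta(\xi-\xi')\,\tau(\eta,\xi,\xi')\,\widehat f(\xi)\,\overline{\widehat g(\xi')}\,d\xi d\xi' .
\]
Let $\bar\xi=(\xi+\xi')/2$ and $\bar v=(a(\xi)-a(\xi'))/(\xi-\xi')$. Denote by $\mu$, $p$, $F$, $S$ the densities $\tau[u,u]$ with the respective symbols
\[
1,\qquad \bar\xi-\eta,\qquad \bar v-y,\qquad(\bar\xi-\eta)(\bar v-y).
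\]
Thus $\mu=\varphi*|u|^2$. The other three are the momentum, the mass flux and the stress, measured relative to the ray $x=ty$. All four are continuous in $t$ and smooth in $x>0$.

Conservation of mass and momentum takes the form
\[
\partial_t\mu+\partial_x\bar v[u,u]=0,\qquad \partial_t\bar\xi[u,u]+\partial_x\big((\bar\xi\bar v)[u,u]+\tfrac12\varphi*|u|^4\big)=0 .
\]
In the coordinates $(t,y)$ this becomes
\begin{equation}\label{laws}
\partial_t(t\mu)+\partial_yF=0,\qquad\partial_t(tp)+\partial_y\big(S+\tfrac12\varphi*|u|^4\big)=-\eta'(y)F .
\end{equation}

The flux has a long tail, caused by the singularity of $a$ at $0$. Let $\mathsf k$ be the kernel of $(a\chi_0)(D)$, so that $|\mathsf k(s)|\lesssim\jb s^{-1-\sigma}$. The part of $\bar v[u,u]$ which comes from $a\chi_0$ is
\begin{equation}\label{Flo}
F^{\rm lo}=\varphi*G^{\rm lo},\qquad G^{\rm lo}(x)=2\iint_{x_1<x<x_2}\mathsf k(x_2-x_1)\im\big(u(x_1)\bar u(x_2)\big)dx_1dx_2 ,
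\end{equation}
because $\partial_xG^{\rm lo}=-2\im(\bar u\,\mathsf k*u)$. Finally, put
\[
n=t^{-1}+\big(\jb\cdot^{-20}1_{|\cdot|\le t^{1/2}}\big)*|u|^2 .
\]
The following lemma is also proved in the Appendix.

\begin{lemma}\label{dens}
For admissible $(t,N)$ there are functions $e\ge0$, $S_0$, $S_1$ and $u^\flat$ such that, in the rescaled variables and for $y\in\Omega_3$,
\begin{gather}
S=S_0+\partial_xS_1,\qquad|S_0|\lesssim e,\qquad|F|+|p|+|S_1|\lesssim(ne)^{1/2}+e,\label{fine}\\
|p|\lesssim n^{1/\sigma'}(n+e)^{1/\sigma},\qquad|F-F^{\rm lo}|\lesssim n^{1/\sigma}(n+e)^{1/\sigma'},\label{crude}\\
|\partial_x\mu|^2+\big(\varphi*|u|^4-\mu^2\big)\lesssim ne,\qquad n\lesssim t^{-1}+|u|^2+e,\label{poinc}\\
|(D-\eta)u^\flat|^2+|u-u^\flat|^2\lesssim e.\label{flat}
\end{gather}
Let $K_N=t_N\int_{t_N\Omega_3}e\,dx$. Then, summing over the $N$ which are admissible at the original time $t$,
\begin{equation}\label{sum}
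\sum_N|N|^{\sigma-1}K_N\lesssim K(t)+t^{-1}.
\end{equation}
\end{lemma}

\subsubsection{Equipartition}

We first prove a statement about a pair of balance laws, in which the dispersion does not appear.

\begin{lemma}\label{hydro}
Let $A\ge1$ and $J=[-8,8]$. Let $m(s,z)\ge0$ be defined on $[1,2]\times[-20,20]$, with $\int m\,dz\le A$ for all $s$. Let $n=1+k*m$, where $k(s,\cdot)\ge0$ is even, nonincreasing on $\R_+$, supported in $[-10,10]$ and of integral at most $A$. Assume that $m,F,p,P,S,G$ are continuous, that $e\ge0$, and that on $[1,2]\times J$
\begin{gather}
m_s+F_z=0,\qquad p_s+\big(P/(2s^2)+S\big)_z=G,\label{A1}\\
0\le P-m^2\le ne,\qquad|F|+|p|+|S|+|G|\le(ne)^{1/2}+e,\label{A2}\\
\int_I|F|\,dz\int_I|p|\,dz\le\int_In\,dz\int_Ie\,dz\quad\text{for all intervals }I\subset J.\label{A3}
\end{gather}
Let $\cE=\int_1^2\int_Je$ and $Q=[4/3,5/3]\times[-3,3]$. Then, with constants depending only on $A$:

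\emph{(a)} $\iint_QP\lesssim1+\cE$.

\emph{(b)} If $\sup_s\int_{-3}^3m\,dz\ge1/A$, there is a constant $c\in[0,A]$ such that
\[
\iint_Q(P-2cm+c^2)\lesssim\cE .
\]
If in addition $\cE$ is small enough, then $c\gtrsim1$.
\end{lemma}

\begin{proof}
\noindent{\bf Step 1: truncation of the density.}
Let $\lambda=100A$. Let $\mathcal N(s,\cdot)$ be the primitive of $m$ with mean zero on $J$. Then $|\mathcal N|\le A$ and $\mathcal N_s=\bar F-F$, where $\bar F$ is the mean of $F$ on $J$. Put
\[
\Psi(s,z)=\frac{z^2}2-\frac1\lambda\int_0^z\mathcal N(s,z')\,dz' .
\]
Let $\Psi^c(s,\cdot)$ be the convex envelope of $\Psi(s,\cdot)$ on $J$, and let $X=\Psi^c_z$. For fixed $s$, we call the components of $\{\Psi^c<\Psi\}$ \emph{gaps}, and the other points \emph{contact points}.

On a gap, $X$ is constant and equals the mean of $\Psi_z$. At an interior contact point, $X=\Psi_z$. Such a point exists, namely the minimum point of $\Psi$. Since $|\Psi_z-z|\le1/100$, it follows that every gap has length at most $1/25$ and that $|X-z|\le1/10$. It also follows that $\int_Im=\lambda|I|$ for every gap $I$ which meets $[-6,6]$. The function $X$ is nondecreasing and $1$-Lipschitz in $z$. Hence $\tilde m:=\lambda(1-X_z)$ takes values in $[0,\lambda]$. It equals $\lambda$ on the gaps, and it equals $m$ almost everywhere else.

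The function $\Psi^c$ is Lipschitz in $s$. If $z$ lies in a gap $(z_1,z_2)$ at time $s_0$, then $\Psi^c(s,z)$ lies below the chord of $\Psi(s,\cdot)$ over $[z_1,z_2]$ for every $s$, with equality at $s_0$. If $z$ is a contact point at time $s_0$, the same holds with $\Psi(s,z)$ in place of the chord. So wherever $\Psi^c_s$ exists, it is obtained from $\Psi_s$ by linear interpolation across the gaps. Differentiating in $z$, we find
\begin{equation}\label{Xs}
X_s=\lambda^{-1}\mathbb E(F-\bar F),
\end{equation}
where $\mathbb E$ replaces a function by its mean on each gap. In particular $X$ is Lipschitz in $(s,z)$.

At a contact point $z\in[-7,7]$ the tangent lies below $\Psi$. This means that $\int_0^r(r-r')m(z\pm r')dr'\le\lambda r^2/2$ for $r\le1$. So the maximal function of $m$ is $O(1)$ at such a point. Consequently
\begin{equation}\label{En}
\mathbb En\lesssim1\qquad\text{on }[-6,6].
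\end{equation}

\noindent{\bf Step 2: the multiplier.}
Take $\omega\in C_c^\infty(-5,5)$ with $0\le\omega\le1$, $\int\omega=1$ and $\omega\ge1/20$ on $[-4,4]$. Then $\Theta(s):=\int\omega(X)dz\ge\int\omega(X)X_z\,dz=1$. Let
\[
c(s)=\lambda\Big(1-\frac1\Theta\Big)=\frac1\Theta\int\omega(X)\tilde m\,dz=\frac1\Theta\int\omega(X)m\,dz\in[0,A],
\]
and define
\[
\psi=(\lambda-c)\int_{-8}^z\omega(X)\,dz'-\lambda\int_{-\infty}^X\omega .
\]
Then $\psi$ is Lipschitz, it vanishes for $|z|\ge6$, and $\psi_z=\omega(X)(\tilde m-c)$. Write $\bar e(s)=\int_Je\,dz$. By \eqref{Xs} and \eqref{A2},
\begin{equation}\label{cprime}
|c'|\lesssim\int_J|F|\lesssim\bar e^{1/2}+\bar e,\qquad|\psi_s|\lesssim\mathbb E|F|+\int_J|F| .
\end{equation}
We apply \eqref{A3} on $J$, on each gap, and at almost every contact point. By \eqref{En} this gives
\begin{equation}\label{err1}
\int|\psi_sp|\,dz\lesssim\bar e .
\end{equation}
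Let $q(s)=\int\omega(X)(\tilde m-c)^2dz$. Then $q\lesssim1$ and $|\psi|\lesssim q^{1/2}$. The integrand of $q$ is constant on the gaps, so \eqref{En} gives $\int\omega(X)(\tilde m-c)^2n\,dz\lesssim q$. By \eqref{A2},
\begin{equation}\label{err2}
\int\big(|\psi_zS|+|\psi p|+|\psi G|\big)dz\lesssim\bar e+(q\bar e)^{1/2}.
\end{equation}

\noindent{\bf Step 3: the pressure term.}
Set
\[
\mathcal Q(s)=\int_{\rm contact}\omega(X)(m+c)(m-c)^2dz+\int_{\rm gaps}\omega(X)(1+P)\,dz .
\]
At contact points in $[-6,6]$ we have $0\le P-m^2\lesssim e$, and therefore
\[
(m-c)(P-c^2)=(m+c)(m-c)^2+O(e).
\]
On a gap $I$ which meets $[-6,6]$, the factor $\omega(X)$ is constant and $\int_IP\ge\int_Im^2\ge\lambda^2|I|$. So $(\lambda-c)\int_I(P-c^2)\ge\int_I(1+P)$. Hence
\[
\int\psi_zP\,dz=\int\psi_z(P-c^2)\,dz\ge\mathcal Q-C\bar e .
\]
Take $\chi\in C_c^\infty(1,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[4/3,5/3]$. We test the second equation of \eqref{A1} against $\chi^2\psi$. By \eqref{err1} and \eqref{err2},
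\begin{equation}\label{Qest}
\int\chi^2\mathcal Q\,ds\lesssim\cE+\cE^{1/2}\Big(\int\chi^2q\,ds\Big)^{1/2}.
\end{equation}
Since $q\lesssim1$ and $\int\omega(X)P\,dz\lesssim1+\bar e+\mathcal Q$, this proves (a).

If $\cE$ is not small, (b) follows from (a) with the constant $0$. If $\cE$ is small, then by \eqref{cprime} the oscillation of $c(s)$ is $O(\cE^{1/2})$. The assumption in (b) then gives $c(s)\gtrsim1$ for all $s$. Hence $q\lesssim\mathcal Q$, and \eqref{Qest} yields $\int\chi^2\mathcal Q\,ds\lesssim\cE$. Moreover
\[
\int\omega(X)\big(P-m^2+(m-c(s))^2\big)dz\lesssim\bar e+\mathcal Q .
\]
Replacing $c(s)$ by the constant $c(1)$ costs $O(\cE)$, which proves (b).
\end{proof}

We now apply this lemma in a sector which is admissible on $[T,2T]$. In the rescaled variables, let
\[
\fm(I)=\sup_{T\le t\le2T}\frac1T\int_{I\cap\Omega_3}\rho\,dy,\qquad\fe(I)=\int_T^{2T}\!\!\int_{tI}e\,dx\,dt .
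\]

\begin{lemma}\label{cell}
Let $y_0\in\Omega_1$ and $T^{-1/2}\le\nu\le1$, with $B(y_0,100\nu)\subset\Omega_2$. Assume that $\|\rho(t)\|^2\le T^3$ on $[T,2T]$ and that
\begin{equation}\label{growth}
\fm(B(y_0,R))\le(20\nu+R)^3\qquad\text{for all }R\ge0 .
\end{equation}

\emph{(a)} We have $\Av_T\int_{B(y_0,\nu)}\rho^2dy\lesssim T^2\nu^5+\fe(B(y_0,9\nu))$.

\emph{(b)} If $\nu=T^{-1/2}$, or if $\fm(B(y_0,\nu))\ge10^{-3}\nu^3$, there is a constant $c$ with $0\le c\lesssim T\nu^2$ and
\[
\Av_T\int_{B(y_0,\nu)}(\rho-c)^2dy\lesssim\fe(B(y_0,9\nu)).
\]
In the second case $c\gtrsim T\nu^2$, provided that $\fe(B(y_0,9\nu))/(T^2\nu^5)$ is small enough.
\end{lemma}

\begin{proof}
We first dispose of the tail \eqref{Flo}. Let $L=\nu t\ge t^{1/2}$, $x_0=ty_0$ and
\[
n_*=\nu^2+\big(\jb\cdot^{-4/3}1_{|\cdot|\le3L}\big)*\mu .
\]
Then $n(x')\lesssim n_*(x)$ for $|x-x'|\le1$. Write $G^{\rm lo}=G_1+G_2$, where $G_1$ is the part of the integral with $x_2-x_1\le L$. Then $|\varphi*G_1|\lesssim n_*$, and
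\[
|\partial_xG_2(x)|\lesssim|u(x)|\int_{|s|>L}|s|^{-1-\sigma}|u(x+s)|\,ds .
\]
By \eqref{growth}, $\int_{B(x_0,R)}|u|\lesssim R^2/t$ as long as $R\ge L$ and $B(x_0,R)\subset t\Omega_3$. For larger $R$ we use $\int_{B(x_0,R)}|u|\lesssim R^{3/4}\|u\|_{L^4}\lesssim R^{3/4}t^{1/2}$. So on $B(x_0,10L)$ the last integral is $\lesssim t^{-1}+t^{1/4-\sigma}\lesssim t^{-1}$. The oscillation of $G_2$ on this interval is therefore $\lesssim L^2/t^2=\nu^2$. By \eqref{crude}, there is $F_0(t)$ such that
\begin{equation}\label{crude2}
|F-F_0(t)|\lesssim n_*^{1/\sigma}(n_*+e)^{1/\sigma'}\qquad\text{on }B(x_0,9L).
\end{equation}

Put $t=Ts$, $y=y_0+\nu z$ and $h=(T\nu^2)^{-1}\le1$. Let $g_h$ be the convolution in $z$ of $g$ with a smooth probability density at scale $h$, supported in $[-h,h]$. Let $g^h$ be the mean of $g$ over $[z-h,z+h]$. In the variable $x$ this window has length $\sim\nu^{-1}$. Define
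\begin{gather*}
\mathsf m=\frac{s\mu_h}{\nu^2},\quad\mathsf F=\frac{F_h-\overline{F_h}}{\nu^3},\quad\mathsf p=\frac{sp_h}{\nu^3},\quad\mathsf P=\frac{s^2(\varphi*|u|^4)_h}{\nu^4},\\
\mathsf S=\frac{S_h}{\nu^4},\quad\mathsf G=-\frac{(\eta'F)_h}{\nu^3},\quad\mathsf e=\frac{e^h+\overline{e^h}}{\nu^4},
\end{gather*}
where the bar denotes the mean over $J$. By \eqref{laws} these functions satisfy \eqref{A1}. By \eqref{growth}, $\int_{-20}^{20}\mathsf m\,dz\lesssim1$. We also have $\nu^{-2}n_*^h\lesssim\mathsf n:=1+k*\mathsf m$, for a kernel $k$ as in Lemma \ref{hydro}.

We average \eqref{fine}, \eqref{crude} and \eqref{crude2} by means of H\"older's inequality. In the term $\partial_xS_1$, the derivative falls on the mollifier and gives a factor $\nu$. We obtain
\begin{gather*}
|\mathsf F|+|\mathsf p|+|\mathsf G|\lesssim(\mathsf n\mathsf e)^{1/2}+\nu\mathsf e,\qquad|\mathsf S|\lesssim(\mathsf n\mathsf e)^{1/2}+\mathsf e,\\
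\nu|\mathsf p|\lesssim\mathsf n^{1/\sigma'}(\mathsf n+\nu^2\mathsf e)^{1/\sigma},\qquad\nu|\mathsf F|\lesssim\mathsf n^{1/\sigma}(\mathsf n+\nu^2\mathsf e)^{1/\sigma'} .
\end{gather*}
Up to a constant, \eqref{A3} follows from the first line if $\nu^2\int_I\mathsf e\le\int_I\mathsf n$, and from the second line otherwise. By \eqref{poinc},
\[
(\varphi*|u|^4-\mu^2)_h\lesssim\nu^{-1}n_*^he^h,\qquad(\mu^2)_h-(\mu_h)^2\lesssim\nu^{-2}n_*^he^h .
\]
Both left sides are nonnegative, so $0\le\mathsf P-\mathsf m^2\lesssim\mathsf n\mathsf e$. Hence Lemma \ref{hydro} applies after $\mathsf e$ is multiplied by a constant, and $\cE\lesssim\fe(B(y_0,9\nu))/(T^2\nu^5)$.

For a constant $c$, the function $\mathsf P-2c\mathsf m+c^2$ is the mollification of $(\rho/(T\nu^2)-c)^2$. Its integral over $[-3,3]$ therefore controls the integral of the latter over $[-1,1]$. Likewise $\int_{-3}^3\mathsf m\,dz\gtrsim\int_{-1}^1\rho/(T\nu^2)\,dz$. This proves (a) and the second case of (b).

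If $\nu=T^{-1/2}$, then $h=1$ and $\mathsf n\lesssim1$, and \eqref{poinc} gives $|\mathsf m_z|^2\lesssim\mathsf e$. Let $c(s)=\int\omega\mathsf m\,dz$. Poincar\'e's inequality bounds $\int_J(\mathsf P-2c\mathsf m+c^2)dz$ by $C\int_J\mathsf e\,dz$. By \eqref{A1}, the oscillation of $c(s)$ is $\lesssim\min(1,\cE^{1/2}+\cE)\lesssim\cE^{1/2}$. This proves the first case of (b).
\end{proof}

\subsubsection{Proof of Proposition \ref{comp}}

Let $\sum_N\chi_N=1$ be a dyadic partition of unity on $\R\setminus\{0\}$, with $\chi_N\ge0$ supported in $\Omega_1^N$. Only sectors with $|N|^{\sigma-1}\gtrsim y_1$ will occur. For them $T^2|N|^{3\sigma-1}\gtrsim T^{-1/100}$. Since $\sigma/(3\sigma-1)<4/9$ and $T\ge T_0$, this gives
\[
T_N\ge T^{1/10},\qquad\|\rho_N\|^2\le C_0|N|^{1-\sigma}\le C_0T_N^2T^{1/100}\le T_N^3 .
\]
In particular these sectors are admissible for all $t\ge T$.

\medskip
\noindent{\bf Step 1: covering of a sector.}
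Fix $N$ such that $\Omega_1^N$ meets $\{|y|\ge y_1\}$, and use the rescaled variables. By \eqref{hyp}, $\fm(\Omega_3)\lesssim\varepsilon_1^{1/2}$. For $\varepsilon_1$ small and $T_0$ large, all the radii below are thus small enough for Lemma \ref{cell}. The function
\[
\nu(y)=\max\Big\{20T^{-1/2},\ \sup_{R\ge0}\big(\fm(B(y,R))^{1/3}-R\big)\Big\}
\]
is $1$-Lipschitz. Choose a maximal family of points $y_j\in\Omega_1$ such that the intervals $B(y_j,\nu_j/200)$ are disjoint, where $\nu_j=\nu(y_j)$. Then the intervals $B(y_j,\nu_j/40)$ cover $\Omega_1$, and the intervals $B(y_j,\nu_j/2)$ have bounded overlap. Condition \eqref{growth} holds at $y_j$ for every $\nu\ge\nu_j/20$.

Let $I_j=B(y_j,\nu_j/20)$. We claim that there are constants $c_j$ with
\begin{equation}\label{cover}
0\le c_j\lesssim T\nu_j^2,\qquad\sum_j\Av_T\int_{I_j}(\rho-c_j)^2dy\lesssim\fe(\Omega_3).
\end{equation}
If $\nu_j>20T^{-1/2}$, the supremum defining $\nu_j$ is attained at some $R_j$. We then put $r_j=\nu_j+R_j$, so that $\fm(B(y_j,R_j))=r_j^3$. Let $\varepsilon_0>0$ be a small constant. There are three cases.

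\smallskip
\noindent{\bf Case 1: $\nu_j=20T^{-1/2}$.}
We apply Lemma \ref{cell}(b) on $I_j$ and sum, using the bounded overlap.

\smallskip
\noindent{\bf Case 2: $\nu_j>20T^{-1/2}$ and $\fe(B(y_j,90r_j))\ge\varepsilon_0T^2r_j^5$.}
We take $c_j=0$. By Lemma \ref{cell}(a) on $I_j$, it remains to bound $\sum T^2\nu_j^5$. Vitali's lemma selects a disjoint subfamily of the intervals $B(y_j,90r_j)$, such that each of these intervals lies in the triple of a selected one of larger or equal radius. The indices attached to a selected index $i$ satisfy $\sum\nu_j^5\le r_i^4\sum\nu_j\lesssim r_i^5$. Hence $\sum T^2\nu_j^5\lesssim\varepsilon_0^{-1}\fe(\Omega_3)$.

\smallskip
\noindent{\bf Case 3: the remaining indices.}
We first apply Lemma \ref{cell}(b) with $\nu=10r_j$. It gives a constant $c\gtrsim Tr_j^2$. For $y\in B(y_j,9r_j)$ and $\varepsilon_0\ll\varepsilon<1$ it follows that
\[
\Av_T\int_{B(y,\varepsilon r_j)}\rho\ge2c\,\varepsilon r_j-C(\varepsilon\varepsilon_0)^{1/2}Tr_j^3\gtrsim\varepsilon Tr_j^3 .
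\]
So $\nu(y)\ge(C^{-1}\varepsilon^{1/3}-\varepsilon)r_j$. We fix $\varepsilon$ small, and then $\varepsilon_0$. Since also $\nu(y)\le10r_j$, we get $\nu\sim r_j$ on $B(y_j,9r_j)$. These intervals therefore have bounded overlap. We now obtain $c_j$ from Lemma \ref{cell}(b) with $\nu=r_j$, and sum. This proves \eqref{cover}.

\medskip
\noindent{\bf Step 2: the function $b$.}
In each sector of Step 1, take a partition of unity on $\Omega_1$ subordinate to the $I_j$, with derivatives $O(1/\nu_j)$, and multiply it by $\chi_N$. We return to the original variables and collect all these intervals. We add $I_0=[-y_1,y_1]$, with $c_0=0$. This gives a smooth partition of unity $\sum\theta_j=1$ on $\R$, subordinate to a cover with bounded overlap. Define
\[
b=\sum_jc_j\theta_j,\qquad\mathcal V(y)=\Av_T\sum_j1_{I_j}(y)(\rho-c_j)^2 .
\]
Then $0\le b\lesssim T|y|^{\sigma'}$ and $\Av_T(\rho-b)^2\le\mathcal V$. By \eqref{cover} and \eqref{sum},
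\begin{equation}\label{P}
\int\mathcal V\,dy\lesssim\cP:=\int_T^{2T}K\frac{dt}t+\Av_T\int_{|y|<y_1}\rho^2dy+T^{-1}.
\end{equation}
In particular $b\in L^2$.

The derivative $\dot g=T^{-1/2}|y|^{1-\sigma'/2}g'$ is invariant, up to sign, under our rescalings. For $j\ne0$ let $\lambda_j=T_N^{1/2}\nu_j$. On $I_j$ we have
\[
1\le\lambda_j\lesssim(T|y|^{\sigma'})^{1/2},\qquad c_j\lesssim\lambda_j^2,\qquad|\dot\theta_j|\lesssim1/\lambda_j .
\]
Fix $y$, and let $c_*$ be the smallest $c_j$ with $y\in I_j$. Then $(c_j-c_*)^2\lesssim\mathcal V(y)$ for these $j$, and
\[
|\dot b|=\Big|\sum_j(c_j-c_*)\dot\theta_j\Big|\lesssim\sum_{j\ne0,\ y\in I_j}\frac{c_j-c_*}{\lambda_j}.
\]
The index $0$ does not contribute, because $c_*=0$ on $I_0$. We deduce that $\dot b^2\lesssim\mathcal V^{1/2}$ and $(1+c_*)\dot b^2\lesssim\mathcal V$. Since also $0\le b-c_*\lesssim\mathcal V^{1/2}$, we conclude that
\begin{equation}\label{bdot}
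(1+b)\dot b^2+\dot b^4\lesssim\mathcal V,\qquad\dot b^2\lesssim T|y|^{\sigma'}.
\end{equation}

\medskip
\noindent{\bf Step 3: the relative energy.}
By \eqref{P}, there is $t_0\in[4T/3,5T/3]$ with $K(t_0)+\|\rho(t_0)-b\|^2\lesssim\cP$. Let
\[
\cX=\cD(t_0)+\sup_{t\ge t_0}\big(K(t)+\|\rho(t)-b\|^2\big),
\]
which is finite by \eqref{apriori}. We have
\[
H-\int b\rho\,dy+\tfrac12\|b\|^2=(B_0v,v)+\tfrac12\|\rho-b\|^2 .
\]
So \eqref{H} gives
\begin{equation}\label{rel}
\cX\lesssim\cP+C_0T^{-1/8}+\sup_{t\ge t_0}\Big|\int b\,\big(\rho(t)-\rho(t_0)\big)dy\Big| .
\end{equation}

Write $b=\sum_Nb_N$, with $b_N(y)=\int_0^y\chi_Nb'$. The partial sums are $O(T|y|^{\sigma'})$, so by \eqref{apriori} we may integrate term by term. In the rescaled variables of the sector $N$,
\[
\Big|\int b_N(x/t)\big(|u|^2-\mu\big)dx\Big|\lesssim t^{-1}\|b_N'\|\,\|\rho\| .
\]
In the original variables this error is at most $C_0T_N^{-1/2}\cP^{1/2}$, by \eqref{bdot}. Its sum over $N$ is at most $\cP+C_0T^{-1/10}$. Again in the rescaled variables, \eqref{laws}, \eqref{fine}, \eqref{poinc} and \eqref{bdot} give
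\begin{align*}
\Big|t\frac d{dt}\int b_N(x/t)\mu\,dx\Big|&=\Big|\int b_N'(x/t)F\,dx\Big|\\
&\lesssim\Big(\frac Tt\Big)^{1/2}\Big(\int_{\Omega_1}(1+\rho)\dot b^2dy\Big)^{1/2}K_N^{1/2}+\frac TtK_N .
\end{align*}
We multiply by $|N|^{\sigma-1}$ and sum, using \eqref{sum} and
\[
\int(1+\rho)\dot b^2dy\le\int(1+b)\dot b^2dy+\|\rho-b\|\,\|\dot b\|_{L^4}^2\lesssim\cP+(\cP\cX)^{1/2}.
\]
We then integrate over $t\ge t_0$ with respect to $dt/t$, and insert the result in \eqref{rel}. For any $M_1\ge2$ this gives
\[
\cX\lesssim\cP+\big(\cP+(\cP\cX)^{1/2}\big)^{1/2}(\cX+\cP)^{1/2}+\int_T^{M_1T}K\frac{dt}t+\frac{\cX}{M_1}+C_0T^{-1/10}.
\]
Taking $M_1$ large and using Young's inequality, we obtain \eqref{compest}. This completes the proofs of Propositions \ref{comp} and \ref{rate}, and of Theorem \ref{th1}. \qed

\section{Proof of Theorem \ref{th2}}\label{s3}

\subsection{Linear estimates}

Define the unitary operators
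\begin{gather*}
\mathcal M_th(x)=t^{-1/2}e^{\ii ta^*(x/t)}h(x/t),\\
U_th=e^{\ii ta}\widehat{\mathcal M_th},\qquad U_\infty h=e^{\ii\pi/4}(a'')^{1/2}\,h\circ a' .
\end{gather*}
A computation gives $(\ii\partial_t-a(D))\mathcal M_th=-\mathcal M_t\mathcal B_th$, where
\[
\mathcal B_th=e^{-\ii ta^*}a(D/t)\big(e^{\ii ta^*}h\big)-a(\eta)h+\frac\ii t\Big(yh'+\frac h2\Big).
\]

\begin{lemma}\label{wkb}
Let $t^{-1/2}\le\delta\le1$. Let $h$ be supported in $\Omega_2$, with $\|h\|_{H^j}\le C_j\delta^{-j}$ for all $j\ge0$. Then
\[
\|\mathcal B_th\|\lesssim(t\delta)^{-2},\qquad\|(U_t-U_\infty)h\|\lesssim(t\delta^2)^{-1}.
\]
\end{lemma}

\begin{proof}
Let $a_1\in C_c^\infty(\R)$ agree with $a$ on $[2^{-4},2^4]$, and let $\mathsf k_1$ be the kernel of $a_1(D)$. By nonstationary phase, $(a-a_1)(D/t)(e^{\ii ta^*}h)$ is $O(t^{-j})$ in $L^2$ for every $j$. The same is true of $a_1(D/t)(e^{\ii ta^*}h)$ outside $\Omega_3$. On $\Omega_3$, Taylor's formula gives
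\begin{align*}
e^{-\ii ta^*}a_1(D/t)\big(e^{\ii ta^*}h\big)&=\int\mathsf k_1(s)e^{\ii t(a^*(y-s/t)-a^*(y))}h(y-s/t)\,ds\\
&=\int\mathsf k_1(s)e^{-\ii s\eta}\Big(h-\frac sth'+\frac{\ii s^2\eta'}{2t}h\Big)ds+O_{L^2}\big(t^{-2}\|h\|_{H^2}\big).
\end{align*}
Since $a'(\eta)=y$ and $a''(\eta)\eta'=1$, the last integral equals $a(\eta)h-\frac\ii t(yh'+h/2)$. This proves the first bound. It follows that $\|\partial_sU_sh\|\lesssim(s\delta)^{-2}$ for $s\ge t$. By stationary phase the limit of $U_sh$ is $U_\infty h$, which gives the second bound.
\end{proof}

\subsection{The main estimates}

Let $V(t)=\mathcal M_t^{-1}u(t)$, so that $|V|^2=\rho$ and $\widehat f=U_tV$. For $h\in C_c^\infty(0,\infty)$, equation \eqref{eq} gives
\begin{equation}\label{Veq}
\ii t\frac d{dt}(V,h)=t(V,\mathcal B_th)+(\rho V,h).
\end{equation}
As in the method of wave packets \cite{IT0}, we average $V$ over a short interval. Proposition \ref{rate} allows us to take this interval longer than $t^{-1/2}$ by a power of $t$.

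Fix $N$ and use the rescaled variables. In what follows, $A$ denotes quantities of the form $C_0(|N|+|N|^{-1})^C$. For $t\ge A$ the sector is admissible, and \eqref{apriori}, \eqref{Krate} and \eqref{sum} give
\[
\|V\|+\|\rho\|\le A,\qquad K_N+\|\rho-\rho_\infty\|^2\le At^{-\gamma}.
\]
By \eqref{flat}, the function $V^\flat=\mathcal M_t^{-1}u^\flat$ satisfies
\[
\|V-V^\flat\|_{L^2(\Omega_3)}\le At^{-1/2},\qquad\|\partial_yV^\flat\|_{L^2(\Omega_3)}\le At^{(1-\gamma)/2}.
\]
Let $\delta=t^{-1/2+\gamma/4}$. Then
\begin{equation}\label{transl}
\sup_{|s|\le\delta}\|V(t,\cdot+s)-V(t)\|_{L^2(\Omega_2)}\le At^{-\gamma/4}.
\end{equation}

Let $\omega_\delta$ be a smooth even mollifier at scale $\delta$, supported in $[-\delta,\delta]$, and let $V_\delta=\omega_\delta*V$. The kernel $t\partial_t\omega_\delta$ has mean zero and bounded $L^1$ norm. So by \eqref{transl}, both $V-V_\delta$ and $(t\partial_t\omega_\delta)*V$ are $O(At^{-\gamma/4})$ in $L^2(\Omega_1)$. By \eqref{Veq}, Lemma \ref{wkb} and duality,
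\[
\|\ii t\partial_tV_\delta-\omega_\delta*(\rho V)\|_{L^2(\Omega_1)}\le At^{-\gamma/4}.
\]
For complex numbers, $\big||z|^2z-|z'|^2z'\big|\lesssim(|z|^2+|z'|^2)|z-z'|$. Hence \eqref{transl} and the Cauchy--Schwarz inequality give
\[
\|\omega_\delta*(\rho V)-\rho V\|_{L^1(\Omega_1)}+\|\rho V-\rho_\infty V_\delta\|_{L^1(\Omega_1)}\le At^{-\gamma/4}.
\]
Therefore
\[
\big\|\partial_t\big(e^{\ii\rho_\infty\log t}V_\delta\big)\big\|_{L^1(\Omega_1)}\le At^{-1-\gamma/4}.
\]
Thus $e^{\ii\rho_\infty\log t}V$ converges in $L^1(\Omega_1)$, at the rate $At^{-\gamma/4}$. It is bounded in $L^4$, so it converges in $L^2(\Omega_1)$ at the rate $At^{-\gamma/12}$. Applying Lemma \ref{wkb} to $\chi_NV_\delta$, we also get
\begin{equation}\label{Ut}
\|(U_t-U_\infty)(\chi_NV)\|\le At^{-\gamma/4}.
\end{equation}

We return to the original variables. This changes $e^{\ii\rho_\infty\log t}$ only by a unimodular factor which does not depend on time. The limits in the different sectors therefore define one function $W$, with $|W|^2=\rho_\infty$. We sum the above bounds over $t^{-\varepsilon}\le|N|\le t^\varepsilon$, with $\varepsilon=\varepsilon(\sigma)$ small. For the other sectors we use \eqref{apriori}, which gives
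\[
\int_{|y|<1/R}(\rho+\rho_\infty)\,dy+\int_{|y|>R}(\rho+\rho_\infty)\,dy\le C_0R^{-1/2},\qquad R\ge1 .
\]
We conclude that, for some $\kappa=\kappa(\sigma)>0$,
\[
\big\|e^{\ii|W|^2\log t}V(t)-W\big\|+\|(U_t-U_\infty)V(t)\|\le C_0t^{-\kappa}.
\]

Set $w_\infty=U_\infty W$. Then $\|w_\infty\|=\|u_0\|$, and
\[
|W(a'(\xi))|^2=\frac{|w_\infty(\xi)|^2}{a''(\xi)}=\frac{|\xi|^{1-\alpha}|w_\infty(\xi)|^2}{\alpha(\alpha+1)} .
\]
This proves \eqref{scat} and the $L^2$ bound in \eqref{phys}. Finally, $e^{\ii|W|^2\log t}V(t)$ converges to $W$ weakly in $L^4$, and the $L^4$ norms converge by \eqref{rholim}. So the convergence in $L^4$ is strong. \qed

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{calc}]
Choose $\chi\in\bS(1)$, supported in $\{|\xi-\tilde\eta|\le\jb{\tilde\eta}/2\}$ and equal to $1$ on $\{|\xi-\tilde\eta|\le\jb{\tilde\eta}/4\}$. On the support of $\chi$ we have $\jb\xi\sim\jb{\tilde\eta}\sim\jb x^{\sigma'-1}$ and $\hbar\sim\Lambda^{-1}$. On the support of $1-\chi$ we have $|l|\sim\Lambda^{1/2}$.

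(i) On the support of $1-\chi$ we use the quotient rule. On the support of $\chi$ we write
\[
c=(\xi-\tilde\eta)\int_0^1\partial_\xi c\big(x,\tilde\eta+s(\xi-\tilde\eta)\big)ds .
\]
We do the same for $l$, for which the integral is $\sim\jb\xi^{\sigma/2-1}$, and divide.

(ii) Let $c\in\bS(\Lambda^{1/2}\hbar^j)$ with $j\ge1$. Then $c=\chi c+ql$, with $\chi c\in\bS(\Lambda^{-1/2})$ and $q\in\bS(\hbar^j)$. The symbol of $(ql)^w-q^w\cL$ is in $\bS(\Lambda^{1/2}\hbar^{j+1})$. After finitely many steps we reach
\begin{equation}\label{div}
c^w=q_1^w\cL+q_2^w,\qquad q_1\in\bS(\hbar),\quad q_2\in\bS(\Lambda^{-1/2}).
\end{equation}
Hence $\|c^wv\|^2\lesssim\cK(v)$. If $c\in\bS(\Lambda^{1/2})$ vanishes on $\Gamma$, we apply this to $c^w-(c/l)^w\cL$. If $c\in\bS(\Lambda\hbar^2)$, we factor out $\Lambda^{1/2}\hbar$ and iterate. This writes $c^w$ as $(\Lambda^{1/2}\hbar)^wc_1^w+c_2^w$, with $c_1\in\bS(\Lambda^{1/2}\hbar)$ and $c_2\in\bS(\Lambda^{-1})$. The bound on the form follows.

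(iii) The kernel of $a_0(D)$ is $O(\jb{x-x'}^{-1-\sigma})$. Let $s=\sigma'/2$. By \eqref{range}, $1/2<s<\sigma+1/2$. Consider the kernel $\jb x^s\jb{x-x'}^{-1-\sigma}\jb{x'}^{-s}$. Where $\jb x\le2\jb{x'}$, it defines a bounded operator by Schur's test. Elsewhere it is $O(\jb x^{s-1-\sigma}\jb{x'}^{-s})$, which is square integrable. So $a_0(D)$ is bounded on $L^2(\jb x^{\sigma'}dx)$, and by duality on $L^2(\jb x^{-\sigma'}dx)$.

Let $v_0=\chi_0(D)v$. Up to a compactly supported symbol, $\jb x^{\sigma'/2}\chi_0(\xi)$ vanishes on $\Gamma$. So (ii) gives $\|\jb x^{\sigma'/2}v_0\|^2\lesssim\cK(v)$. Since $a_0(D)v=a_0(D)v_0$, this proves (iii).

(iv) If $q\in\bS(\hbar)$, then $q^w$ is compact. Hence
\[
\|q^wg\|\le\varepsilon\|g\|+C_{\varepsilon,j}\|\jb x^{-j}\jb D^{-j}g\|\qquad\text{for all }j .
\]
Taking $g=\cL v$ and $j$ large gives $\|q^w\cL v\|\le\varepsilon\|\cL v\|+C_\varepsilon\cR(v)^{1/2}$. In view of \eqref{div}, this settles the first two items. The third item is clear. Next, $\|\jb x^{-\sigma'/2}v_0\|^2\lesssim\cR(v)$, so by interpolation
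\begin{equation}\label{interp}
\|\jb x^sv_0\|^2\le\varepsilon\cK(v)+C_\varepsilon\cR(v)\qquad\text{for }s<\sigma'/2 .
\end{equation}
The case $s=0$ gives the fourth item.

For the last item, take $\chi_1\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. The symbol of $\chi_1(D)\Phi(1-\chi_0(D))$ belongs to $\bS(\hbar^j)$ for every $j$. So we may replace $v$ by $v_0$ in $([a_0(D),\Phi]v,v)$, with an error $O(\cR(v))$. The kernel of the commutator is
\[
O\big((\jb x+\jb{x'})^{\sigma'-1}\jb{x-x'}^{-\sigma}\big).
\]
We multiply it by $\jb x^{-s}\jb{x'}^{-s}$, with $s<\sigma'/2$ close to $\sigma'/2$. Where $\jb x\sim\jb{x'}$, the result satisfies Schur's test. Elsewhere it is square integrable, by \eqref{range}. We conclude by \eqref{interp}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dens}]
\noindent{\bf Step 1: the local energy.}
Let $\Pi_j$ be a smooth Fourier cutoff, equal to $1$ on $[2^{-j},2^j]$ and supported in $[2^{-j-1},2^{j+1}]$. Let $\Pi^{\rm lo}$ be one which equals $1$ for $|\xi|\le2^{-8}$ and is supported in $|\xi|\le2^{-7}$. Let $\chi(y)$ be smooth, equal to $1$ on $\Omega_5$ and supported in $\Omega_6$. Let $\chi_+(y)$ be smooth, equal to $1$ for $\eta\ge2^{-5}$ and to $0$ for $\eta\le2^{-6}$. Put
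\begin{gather*}
u^\flat=\Pi_{12}u,\quad w=(1-\Pi_7)u,\quad g=\chi\jb D^{\sigma/2}w,\quad w_0=\Pi^{\rm lo}u,\quad f_0=a_0(t^{1/\sigma}D)u,\\
E_N=\|\chi(D-\eta)u^\flat\|^2+\|g\|^2+\|\chi_+w_0\|^2+t^{-2}\|\chi u^\flat\|^2+\|\chi_+f_0\|^2 .
\end{gather*}
We claim that
\begin{equation}\label{EN}
\sum_N|N|^{\sigma-1}t_NE_N\lesssim K .
\end{equation}
Let $\mathsf N=t_N^{1/\sigma}$, which is large. For a symbol $c(y,\xi)$ we have
\[
|N|^{\sigma-1}t_N\|c(x/t_N,D)u_N\|^2=\|c_N(x,D)v\|^2,\qquad c_N=\mathsf N^{\sigma/2}c(\pm x/\mathsf N^{\sigma-1},\pm\xi/\mathsf N),
\]
where $\pm$ is the sign of $N$. For each of the first three terms of $E_N$, the finite sums $\sum_N\epsilon_Nc_N$ with $\epsilon_N=\pm1$ are bounded in $\bS(\Lambda^{1/2})$ and vanish on $\Gamma$. For the fourth term they are bounded in $\bS(\Lambda^{1/2}\hbar)$. We apply Lemma \ref{calc}(ii) and average over the signs $\epsilon_N$. The fifth term sums to $O(\|\jb x^{\sigma'/2}a_0(D)v\|^2)$, and Lemma \ref{calc}(iii) applies. This proves \eqref{EN}.

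Call a function \emph{controlled} if its norm in $L^1(t\Omega_3)$ is $O(E_N)$, up to a negligible error. The function $e$ will be $t^{-100}$ plus the moduli of finitely many controlled functions. Then \eqref{sum} follows from \eqref{EN}. We omit negligible errors from now on, since they are absorbed by the terms $t^{-100}$ in $e$ and $t^{-1}$ in $n$. The first controlled function is
\[
e_1=\jb\cdot^{-2}*\Big(\chi^2|(D-\eta)u^\flat|^2+t^{-2}\chi^2|u^\flat|^2+|g|^2+\sum_{j\ge1}|\Delta_jg|^2\Big),
\]
where the $\Delta_j$ are enlarged Littlewood--Paley projections. We also include $|(D-\eta)u^\flat|^2$ in $e$.

\medskip
\noindent{\bf Step 2: the oscillation of $|u|$.}
Since $\sigma>1$, the kernel of $(1-\Pi_{12})\jb D^{-\sigma/2}$ belongs to $L^2$ with every polynomial weight. As $u-u^\flat=(1-\Pi_{12})w$, this gives $|u-u^\flat|^2\lesssim e_1$ on $t\Omega_4$, and hence \eqref{flat}. Moreover $|\partial_x|u^\flat||\le|(D-\eta)u^\flat|$. It follows that
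\[
\big||u(x+s)|-|u(x)|\big|^2\lesssim\jb s^3e_1(x),\qquad x\in t\Omega_3,\quad|s|\le t^{1/2}.
\]
This implies $n\lesssim t^{-1}+|u|^2+e$. It also implies
\[
\varphi*|u|^4-\mu^2=\frac12\iint\varphi(s)\varphi(s')\big(|u(x+s)|^2-|u(x+s')|^2\big)^2dsds'\lesssim ne .
\]

\medskip
\noindent{\bf Step 3: frequencies of unit size.}
We split the symbols of $p$, $F$, $S$ and $\partial_x\mu$ by means of $\Pi_9(\bar\xi)$ and $1-\Pi_9(\bar\xi)$. The first part acts only on $u^\flat$. After multiplication by $\vartheta$ it is smooth and compactly supported, so its kernel is a Schwartz function.

We freeze $\eta$ at the point $x$ where the density is evaluated. Since $|\eta(x'/t)-\eta(x/t)|\lesssim|x-x'|/t$ on $t\Omega_4$, every rapidly decreasing kernel $k$ satisfies, at the point $x$,
\[
k*|(D-\eta(x/t))u^\flat|\lesssim e_1^{1/2},\qquad k*|u^\flat|\lesssim\min\big(n^{1/2},te_1^{1/2}\big).
\]
The symbols of $p$, $F$ and $\partial_x\mu$ vanish at $\xi=\xi'=\eta$. They can thus be written as $(\xi-\eta)\tau_1+(\xi'-\eta)\tau_2$, and they contribute $O((ne_1)^{1/2})$.

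For $S$ we use two facts: $\bar v-a'(\bar\xi)$ is divisible by $(\xi-\xi')^2$, and
\[
(\bar\xi-\eta)^2=(\xi-\eta)(\xi'-\eta)+\tfrac14(\xi-\xi')^2 .
\]
So the symbol has the form $(\xi-\eta)(\xi'-\eta)\tau_3+(\xi-\xi')^2\tau_4$, with $\tau_3$ and $\tau_4$ smooth. The first term contributes $O(e_1)$. Let $S_1=-\ii((\xi-\xi')\tau_4)[u^\flat,u^\flat]$, which is $O((ne_1)^{1/2})$. The second term contributes
\[
\partial_xS_1+\ii t^{-1}\eta'\,\big((\xi-\xi')\partial_\eta\tau_4\big)[u^\flat,u^\flat]=\partial_xS_1+O(e_1).
\]

\medskip
\noindent{\bf Step 4: the other frequencies.}
The second part acts only on $w$. We show that it is controlled, and we add its modulus to $e$. This completes the proof of \eqref{fine}. It also completes the proof of \eqref{poinc}, because $|\partial_x\mu|\lesssim n$.

The symbols are combinations, with bounded coefficients depending on $y$, of $1$, $\xi-\xi'$, $\bar\xi$, $\bar v$ and $\bar\xi\bar v$. We decompose them into a piece with $|\bar\xi|\le2$ and pieces $\tau_j$ with $|\bar\xi|\sim2^j$, $j\ge1$. If the symbol has order $r\le\sigma$, the kernel of $\vartheta\tau_j$ is
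\[
O\big(2^{j(r+1)}\jb{2^j(s-s')}^{-i}\jb s^{-i}\big)\qquad\text{for every }i .
\]
We apply this bound once as it stands, and once after dividing the symbol by $\jb\xi^{\sigma/2}\jb{\xi'}^{\sigma/2}$. The density associated with $\tau_j$ is then bounded by a constant times
\begin{equation}\label{dyadic}
2^{jr}\min\Big(n,\ 2^{-j\sigma}\jb\cdot^{-2}*|\Delta_jg|^2\Big).
\end{equation}
The sum over $j\ge1$ is therefore $O(e_1)$.

In the piece $|\bar\xi|\le2$, only the factor $\bar v$ is singular. There we may replace $a$ by
\[
a\chi_0=a_t\chi_0+t^{-1}a_0(t^{1/\sigma}\cdot),\qquad a_t=t^{-1}\tilde a(t^{1/\sigma}\cdot).
\]
The kernel of $(a_t\chi_0)(D)$ is $O(\jb s^{-1-\sigma}\jb{t^{-1/\sigma}s}^{-i})$ for every $i$. By a formula like \eqref{Flo}, its flux is an integral of $w(x+s)\bar w(x+s')$ against a measure of mass $O(1)$. The mass of this measure outside $|s|+|s'|\le t^{(1+1/\sigma)/2}$ is negligible. Multiplying the symbol by a smooth compactly supported function preserves both properties. The resulting densities have norm $O(\|w\|^2_{L^2(t\Omega_4)})$ in $L^1(t\Omega_3)$, so they are controlled. The same holds for the symbols which do not contain $\bar v$.

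For the term $t^{-1}a_0(t^{1/\sigma}\cdot)$, both frequencies are smaller than $2^{-19}$ in modulus. The corresponding density tends to $0$ as $x\to+\infty$. Its derivative is $t^{-1}$ times a sum of bilinear expressions in $f_0$ and $w_0$ with Schwartz kernels. Integrating from $+\infty$, we see that it is $O(t^{-1}\|\chi_+f_0\|\,\|\chi_+w_0\|)$ on $t\Omega_3$. So it is controlled as well.

\medskip
\noindent{\bf Step 5: proof of \eqref{crude}.}
The symbols of $p$ and $F-F^{\rm lo}$ are smooth, of orders $r=1$ and $r=\sigma-1$. Bounded frequencies contribute $O(n)$. By \eqref{dyadic}, the other frequencies contribute
\[
\lesssim\sum_{j\ge1}2^{jr}\min(n,2^{-j\sigma}e)\lesssim n^{1-r/\sigma}(n+e)^{r/\sigma}. \qedhere
\]
\end{proof}

\end{document}
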